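# Spheres and balls in nilpotent groups of class three: discretization to second order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the error term in Pansu's formula $\#B_n\sim cn^d$ for the growth of a nilpotent group. It is conjectured to be $O(n^{d-1})$, which would also give spheres of order $n^{d-1}$. Both statements are known in class at most two. We prove that in class three the spheres have exact order $n^{d-1}$ for every generating set, and that the conjecture for balls holds for every horizontal generating set. In every class $r\ge3$ we improve the known error $O(n^{d-1/r})$ to $O(n^{d-1/(r-1)})$. We also answer a question of Breuillard and Le Donne: a word metric need not lie at bounded distance from any left-invariant metric on the Malcev completion. In class three the optimal distance is of order $n^{1/3}$. The proofs treat words as discretized trajectories of a switching system and show that this discretization has quadratic accuracy.

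## I. Introduction

Let $\Gamma$ be a torsion-free nilpotent group of class $r$ with a finite symmetric generating set $S$. It is a lattice in a simply connected Lie group $G$. We write $\ell(g)$ for the word length, and $B_n$, $S_n$ for the ball and the sphere of radius $n$. Pansu [12] proved that
$$\#B_n=c\,n^d+o(n^d),\qquad c>0, \tag{1}$$
where $d$ is the growth degree.

### A. Statement of the problem

A folklore conjecture, recorded by Breuillard and Le Donne [3], says that the error in (1) is $O(n^{d-1})$. It implies that $\#S_n\asymp n^{d-1}$. Stoll [15] proved the conjecture for $r\le2$. For $r\ge3$ the error was bounded by $O(n^{d-2/(3r)})$ in [3], and then by $O(n^{d-1/r})$ in the thesis of Gianella [5]; see the account in [1]. To our knowledge the latter is the best published bound, for spheres as well as for balls. Recent estimates for continuous metrics on $G$ can be found in [9].

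Stoll's argument compares $\ell$ with the norm $\|\cdot\|$ on $G$ obtained by allowing real powers of the generators. For $r\le 2$ the difference is bounded. Breuillard and Le Donne conjectured that it is bounded for all $r$. They also raised the weaker question of whether *some* left-invariant metric on $G$ lies at bounded distance from the word metric. Bodart [1] disproved their conjecture in class three, so this direct route to the error term is closed.

### B. Overview of the main results

Our main result, Theorem 5, improves the bounds for spheres and balls in every class $r\ge3$. For $r=3$ it reaches the conjectured exponent for all spheres, and for the balls of horizontal generating sets. Theorem 7 explains how this is compatible with Bodart's example. In class three, $\ell-\|\cdot\|$ is of order $n^{1/3}$ in the worst case but is bounded on average.

The method comes from the work of Mejstrik and Protasov [11] on switching systems with dwell time. A grid of step $h$ approximates their trajectories only to first order, yet the Lyapunov exponent is approximated to order $h^2$. The reason is that a point between two grid times lies within $O(h^2)$ of a chord, and convex combinations do not increase an extremal norm. The dwell time limits how often this error is paid.

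A product of real powers of generators is a trajectory of a switching system on $G$. An ordinary word is a trajectory that switches only at integer times, so after rescaling by $n$ the step is $h=1/n$. We again write each time as a convex combination of the neighbouring grid times, and the first-order error cancels.

There is no convex norm here to absorb the combination. Instead, we realize it by a single word that changes its rounding rule a bounded number of times. Each change costs $O(h^2)$, like a switch in [11]. The remaining error is removed by inserting a few letters. This is cheap unless the word is narrow in the sense of Definition 3, and narrow words reach only a small set of points.

Several tools are borrowed:

- Rounding with a random phase is classical dithering [14].
- Cutting a path into boundedly many pieces with a prescribed sum was used for periodic metrics by Burago [4].
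- Correcting an endpoint by conjugated insertions goes back to [10], [7].
- Our estimate for narrow words is a quantitative Sard theorem in the style of [19], related to the results of [8].

Higher-order discretization of switching and control-affine systems was studied earlier in [13], [18].

**Remark 1.** We do not prove the full conjecture. For $r=3$ and a non-horizontal generating set, our error for balls is $O(n^{d-1/2})$. For $r\ge4$ all our exponents fall short of the conjectured ones. The absence of torsion is not a restriction, because factoring out a finite normal subgroup changes word lengths by $O(1)$.

### C. The structure of the paper

Section II fixes the notation. The results are stated in Section III and proved in Section IV, apart from the estimate for narrow words, which occupies Section V. Section VI contains examples and the lower bound in Theorem 7.

From now on $r\ge3$. Constants denoted by $C$ may change from line to line. They depend only on $G$, $S$, the choices made in Section II, and the parameter $R$ when it is present.

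## II. Preliminary facts. Real words and dilations

We identify $G$ with its Lie algebra $\mathfrak g$ by the exponential map, so that $x^t=tx$. Let $\mathfrak g^{(j)}$ be the lower central series. Choose subspaces $V_j$ with $\mathfrak g^{(j)}=V_j\oplus\mathfrak g^{(j+1)}$, and a Euclidean norm $|\cdot|$ making them orthogonal. Let $\pi_j$ be the projection onto $V_j$, and put
$$\delta_tx=\sum_j t^j\pi_jx,\qquad |x|_n=|\delta_{1/n}x|,\qquad N(x)=\max_j|\pi_jx|^{1/j}.$$
The growth degree is $d=\sum_j j\dim V_j$.

Keeping only the $V_{i+j}$-component of $[V_i,V_j]$ defines the graded group $G_\infty$ on the same space. We call $S$ *horizontal* if the $V_j$ can be chosen so that $G=G_\infty$ and $S\subset V_1$. In that case we make this choice.

For real $n\ge1$ we have $|[x,y]|_n\le C|x|_n|y|_n$, and $|y|_n\le n^{-j}|y|$ for $y\in\mathfrak g^{(j)}$. Suppose that $|x|_n$, $|y|_n$ and $\sum|z_i|_n$ are at most $R$. The Baker–Campbell–Hausdorff (BCH) formula then gives
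$$|x^{-1}y|_n\asymp|x-y|_n,\qquad |xyx^{-1}|_n\le C|y|_n,\qquad \Big|z_1\cdots z_k-\sum z_i\Big|_n\le C\Big(\sum|z_i|_n\Big)^2, \tag{2}$$
uniformly in $n$ and $k$.

**Definition 2.** A *real word* is an expression $w=a_1^{t_1}\cdots a_k^{t_k}$ with $a_i\in S$ and $t_i>0$. Its *length* is $L(w)=\sum t_i$. Its *value* $\bar w$ is the product in $G$. Its *graded value* $\bar w^\infty$ is the product of the elements $t_i\pi_1a_i$ in $G_\infty$. We put
$$\|x\|=\inf\{L(w):\bar w=x\},\qquad \|x\|_\infty=\inf\{L(w):\bar w^\infty=x\}.$$

The first quantity is the *Stoll norm*. The second satisfies $\|\delta_tx\|_\infty=t\|x\|_\infty$. The elements $\pi_1a$, $a\in S$, are rational in $G_\infty$, so they generate a lattice there. Hence whatever we prove for $(G,S)$ applies to $(G_\infty,\pi_1S)$ too.

Let $\alpha w$ denote $w$ with all exponents multiplied by $\alpha>0$. By BCH, $\bar w=\varphi_1+\dots+\varphi_r$, where $\varphi_j\in\mathfrak g^{(j)}$ is homogeneous of degree $j$ in the exponents and $|\varphi_j|\le CL(w)^j$. Moreover, $\bar w^\infty=\sum\pi_j\varphi_j$. Therefore, for $L(w)\le Rn$ and $\alpha\le1$,
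$$|\bar w|_n\le C,\qquad |\bar w-\bar w^\infty|_n\le \frac Cn,\qquad |\overline{\alpha w}-\delta_\alpha\bar w|_n\le \frac{C(1-\alpha)}n. \tag{3}$$

Fix a bounded Borel fundamental domain $F\ni e$, and extend $\ell$ to $G$ by setting $\ell(x)=\ell(g)$ for $x\in gF$. Normalize Lebesgue measure so that $\operatorname{vol}F=1$. Then
$$\#B_n=\operatorname{vol}\{\ell\le n\},\qquad \#S_n=\operatorname{vol}\{\ell=n\},\qquad \|x\|\le\ell(x)+C .$$

**Theorem A** [6]. *The functions $1+\ell(x)$, $1+\|x\|$ and $1+N(x)$ are comparable up to constant factors.*

For $\lambda\in V_r^*$ and $X\in V_1$, let $\beta_\lambda X$ be the functional $Y\mapsto\lambda([X,Y])$ on $V_{r-1}$. Since $[V_1,V_{r-1}]=V_r$, the operator $\beta_\lambda$ is nonzero whenever $\lambda\neq0$.

**Definition 3.** Let $p_0=e,p_1,\dots,p_k$ be the values of the prefixes of $w$. The *width* of $w$ is
$$\operatorname{wd}(w)=\min_{|\lambda|=1}\ \max_i|\beta_\lambda\pi_1p_i| .$$

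Clearly $\operatorname{wd}(\alpha w)=\alpha\operatorname{wd}(w)$ and $\operatorname{wd}(w)\le CL(w)$. Splitting a factor $a^t$ into two does not change the width.

**Theorem B** [17]. *Given $m$ nonatomic probability measures on an interval and $\mu\in[0,1]$, there is a union of at most $m$ intervals that has measure $\mu$ for each of them.*

**Lemma 4.** *Let $f_1,\dots,f_k$ be vectors of norm at most $\varepsilon$ in a $D$-dimensional normed space, and let $\mu\in[0,1]$. There is a union $E$ of at most $D+1$ intervals of integers such that $\sum_{i\in E}f_i$ is within $2(D+1)\varepsilon$ of $\mu\sum_{i=1}^k f_i$.*

*Proof.* Let $f=f_i$ on $(i-1,i]$. Apply Theorem B to Lebesgue measure and to the $D$ densities obtained by adding a large constant to the coordinates of $f$, all normalized. The resulting set carries the fraction $\mu$ of $\int f$. Round its endpoints down to integers. ∎

## III. The fundamental theorem

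**Theorem 5.** *Let $\Gamma$ have class $r\ge3$, and let $c=\operatorname{vol}\{\|x\|_\infty\le1\}$. For every finite symmetric generating set,*
$$\#S_n=O\big(n^{d-\frac1{r-2}}\big),\qquad \#B_n=\operatorname{vol}\{\|x\|\le n\}+O\big(n^{d-\frac1{r-2}}\big), \tag{4}$$
*and*
$$\#B_n=c\,n^d+O\big(n^{d-\frac1{r-1}}\big). \tag{5}$$
*If $S$ is horizontal, the error in (5) is $O\big(n^{d-\frac2{r-1}}\big)$.*

**Corollary 6.** *In class three, $\#S_n\asymp n^{d-1}$ for every $S$, and $\#B_n=cn^d+O(n^{d-1})$ for every horizontal $S$.*

*Proof.* Only the lower bound for spheres remains, and it is standard. Take $g$ with $\ell(g)=2n+1$. Then $B_ng$ is disjoint from $B_n$, so
$$\#B_n=\#(B_ng\setminus B_n)\le(2n+1)\max_{a\in S}\#(B_na\setminus B_n)\le(2n+1)\,\#S_{n+1}.\qquad∎$$

**Theorem 7.**

1. *For all $g\in\Gamma$ we have $0\le\ell(g)-\|g\|\le C\,\ell(g)^{1-2/r}$.*
2. *If $r=3$, the average of $\ell(g)-\|g\|$ over $B_n$ is bounded uniformly in $n$.*
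3. *There is a pair $(\Gamma,S)$ of class three such that every left-invariant metric $\varrho$ on $G$ satisfies*
$$\limsup_{g\in\Gamma,\ g\to\infty}\frac{|\ell(g)-\varrho(e,g)|}{\ell(g)^{1/3}}>0 .$$

**Remark 8.** By parts 1 and 3, in class three the Stoll metric achieves the best worst-case order possible for a left-invariant metric. By (4), the conjecture for balls in class three is equivalent to the same statement for the continuous Stoll balls.

## IV. Proofs of the main results

We first replace a real word by an ordinary one with a quadratic error. We then remove this error at a cost governed by the width. Finally, we integrate that cost along the orbits of the dilations.

**Lemma 9.** *Let $L(w)\le Rn$. There is an ordinary word $v$ such that*
$$L(v)\le L(w)+C,\qquad \operatorname{wd}(v)\ge\operatorname{wd}(w)-C,\qquad \bar v=\bar w\,z\,f,$$
*where $|z|_n\le Cn^{-2}$ and $|f|\le C$.*

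*Proof.* We may assume that all $t_i\le1$. For $a\in S$, let $\tau_a(i)$ be the sum of the $t_j$ with $j\le i$ and $a_j=a$. Given a *phase* $\theta\in[0,1)^S$, put
$$K_a(i)=\lfloor\tau_a(i)+\theta_a\rfloor,\qquad \nu_i=K_{a_i}(i)-K_{a_i}(i-1),\qquad U_i=\sum_{a\in S}\big(K_a(i)-\tau_a(i)\big)a .$$
Then $\nu_i\in\{0,1\}$ and $|U_i|\le C$. Over any interval of indices, the sums of the $\nu_i$ and of the $t_i$ differ by at most $C$.

Let $p_i$ and $q_i$ be the values of the prefixes of $w$ and of $a_1^{\nu_1}\cdots a_k^{\nu_k}$. Set $h_i=q_iU_i^{-1}p_i^{-1}$, so that $h_0=e$. Then
$$h_{i-1}^{-1}h_i=p_{i-1}\big(U_{i-1}\,a_i^{\nu_i}\,U_i^{-1}\,a_i^{-t_i}\big)p_{i-1}^{-1}.$$
We have $U_i=U_{i-1}+(\nu_i-t_i)a_i$. By BCH, the product in parentheses equals $\frac12(\nu_i+t_i)[U_{i-1},a_i]$ plus an element of $\mathfrak g^{(3)}$ of norm at most $C(\nu_i+t_i)$. Thus, in the norm $|\cdot|_n$,
$$h_{i-1}^{-1}h_i=\Phi_i(\theta)+O\big((\nu_i+t_i)n^{-3}\big),\qquad \Phi_i(\theta)=\tfrac12(\nu_i+t_i)\operatorname{Ad}_{p_{i-1}}[U_{i-1},a_i], \tag{6}$$
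and $|\Phi_i(\theta)|_n\le C(\nu_i+t_i)n^{-2}$.

*The first-order error cancels in the convex hull.* Let $\theta$ be uniformly distributed. The mean of $K_a(i)$ is $\tau_a(i)$. The bracket $[U_{i-1},a_i]$ therefore has mean zero, and it depends only on the $\theta_a$ with $a\ne a_i$. The number $\nu_i$ depends only on $\theta_{a_i}$. Hence every $\Phi_i$ has mean zero. Put $D=\dim\mathfrak g$. By Carathéodory's theorem there are phases $\theta^0,\dots,\theta^m$, with $m\le D$, and positive weights $\mu_j$ of sum one such that
$$\sum_j\mu_j\sum_i\Phi_i(\theta^j)=0 .$$

*One word realizes this combination.* We let the phase depend on $i$, starting from $\theta(i)=\theta^0$. For $j=1,\dots,m$ in turn, apply Lemma 4 to the vectors $\Phi_i(\theta^j)-\Phi_i(\theta(i))$ with $\mu=\mu_j/(\mu_0+\dots+\mu_j)$, and set $\theta(i)=\theta^j$ on the resulting set $E$. The final schedule changes phase at most $C$ times and satisfies
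$$\Big|\sum_i\Phi_i(\theta(i))\Big|_n\le Cn^{-2}. \tag{7}$$

Build $v$ by rounding the $i$th factor of $w$ with the phase $\theta(i)$. Where the phase changes after index $i$, insert the word $\prod_a a^{K_a^{\rm new}(i)-K_a^{\rm old}(i)}$. It has at most $\#S$ letters. Define $q_i$ and $h_i$ as before, using the prefixes of $v$ and the current phase. A change of phase multiplies $h_i$ by the $p_i$-conjugate of a bounded element of $\mathfrak g^{(2)}$. This factor has $|\cdot|_n$-norm at most $Cn^{-2}$.

Since $\sum(\nu_i+t_i)\le Cn$, the norms of all the factors of $h_k$ sum to at most $C/n$. The last inequality in (2), together with (6) and (7), gives $|h_k|_n\le Cn^{-2}$. Now $\bar v=h_k\bar wU_k$, so we take $z=\bar w^{-1}h_k\bar w$ and $f=U_k$. The bound on $L(v)$ holds because there are boundedly many stretches of constant phase. The bound on the width follows from $\pi_1q_i-\pi_1p_i=\pi_1U_i$. ∎

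**Lemma 10.** *Let $v$ be an ordinary word of positive width, and let $z\in\Gamma\cap V_r$. Then*
$$\ell(\bar vz)\le L(v)+C+C\big(|z|/\operatorname{wd}(v)\big)^{\frac1{r-1}} .$$

*Proof.* Let $q_i$ be the value of the first $i$ letters of $v$. Fix elements $y_j\in\Gamma\cap\mathfrak g^{(r-1)}$ whose projections form a basis of $V_{r-1}$. By Definition 3 and the separation theorem, the convex hull of the vectors $\pm[q_i,y_j]$ contains the ball of radius $\operatorname{wd}(v)/C$ in $V_r$. By Carathéodory's theorem, $z$ is a sum of at most $C$ terms $b\,[q_i,y_j]$ with $|b|\le C|z|/\operatorname{wd}(v)$.

Inserting $y\in\mathfrak g^{(r-1)}$ after the $i$th letter multiplies the value on the left by $y+[q_i,y]$. Since $r\ge3$, the ideal $\mathfrak g^{(r-1)}$ is abelian, so the effects of such insertions add up.

Consider one term $b\,[q_i,y]$, and write $b=m+\mu$ with $m\in\mathbb Z$ and $\mu\in[0,1)$. Insert $y^m$ after the $i$th letter and $y^{-m}$ at the beginning. This contributes $m[q_i,y]$. By Theorem A it costs at most $C|m|^{1/(r-1)}$ letters.

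For the fractional part, apply Lemma 4 to the $V_1$-components of the first $i$ letters. We obtain at most $C$ intervals $(i',i'']$ such that
$$\sum(\pi_1q_{i''}-\pi_1q_{i'})=\mu\,\pi_1q_i+O(1).$$
Insert $y^{-1}$ after each position $i'$ and $y$ after each position $i''$. This costs at most $C$ letters and contributes $\mu[q_i,y]+O(1)$, an element of $V_r$.

After all the terms are treated, the value differs from $\bar vz$ by a bounded central element of $\Gamma$. We append a word for it. ∎

**Theorem 11.** *Let $L(w)\le Rn$, $n^{-2}\le\eta\le n^{-1}$ and $|\bar w-x|_n\le R\eta$. Then*
$$\ell(x)\le L(w)+Cn\min\Big\{\eta^{\frac1r},\ \Big(\frac{n\eta}{\operatorname{wd}(w)}\Big)^{\frac1{r-1}}\Big\}. \tag{8}$$

*Proof.* Let $x\in gF$ with $g\in\Gamma$, and take $v$ from Lemma 9. By (2), $\bar v^{-1}g=uf$, where $|u|_n\le C\eta$ and $f$ is bounded.

Put $M=n\eta^{1/(r-1)}$, so that $M\ge1$. For $j<r$ we have $|\pi_ju|\le Cn^j\eta\le CM^j$. Theorem A, applied in $G/V_r$, gives $\bar v^{-1}g=zy$ with $y\in\Gamma$, $\ell(y)\le CM$ and $z\in\Gamma\cap V_r$. By BCH,
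$$|z|\le C(n^r\eta+M^r)\le Cn^r\eta .$$

We have $\ell(g)\le\ell(\bar vz)+CM$. Since $\operatorname{wd}(w)\le Cn$, the term $CM$ is absorbed by either bound in (8). The first bound follows from $\ell(z)\le Cn\eta^{1/r}$.

If $\operatorname{wd}(w)$ exceeds a suitable constant, then $\operatorname{wd}(v)\ge\operatorname{wd}(w)/2$, and Lemma 10 gives the second bound. Otherwise the second bound follows from the first, because $\eta^{1/r}\le(n\eta)^{1/(r-1)}$. ∎

The next lemma says that narrow words end in a small set. It is proved in Section V. Let $W(R,s)$ be the closed $s$-neighbourhood of the set of graded values of real words with length at most $R$ and width at most $s$.

**Lemma 12.** *For every $R$ there is $\gamma>0$ such that $\operatorname{vol}W(R,s)\le Cs^{1+\gamma}$ for $0<s\le1$.*

*Proof of Theorem 5.* Let $\Xi=\{N=1\}$. In the polar coordinates $x=\delta_t\xi$, $\xi\in\Xi$, Lebesgue measure is $t^{d-1}dt\,d\sigma(\xi)$ for a finite measure $\sigma$.

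Choose $R_0$ so that $\|\delta_t\xi\|+1$ and $\|\delta_t\xi\|_\infty+1$ are at most $R_0t$ for all $t\ge1$ and $\xi\in\Xi$. Define
$$\kappa(\xi)=\min\big\{1,\ \inf\{s>0:\xi\in W(R_0,s)\}\big\}.$$
If $\kappa(\xi)<s\le1$, then $\delta_t\xi\in W(2R_0,2^rs)$ for $1\le t\le2$. Lemma 12 gives $\sigma\{\kappa<s\}\le Cs^{1+\gamma}$. Hence
$$\int_\Xi\frac{d\sigma}{\kappa}<\infty. \tag{9}$$

Fix $\xi$ with $\kappa=\kappa(\xi)>0$. For $t\ge1$ and $t^{-2}\le\eta\le t^{-1}$, put
$$\mathcal E_t(\eta)=t\,(\eta/\kappa)^{\frac1{r-1}}\ \ge1 .$$

*Step 1: the cost of correction.* Let $w$ have length at most $R_0t$, and let its value or its graded value be $\delta_t\xi$. By (3), the graded value of $t^{-1}w$ is within $C/t$ of $\xi$. Therefore either $\operatorname{wd}(w)\ge\kappa t$, or $\kappa\le C/t\le C\eta^{1/r}$.

Take $n=t$ in (8). In the first case use the second term of the minimum, and in the second case use the first term. Either way, the error term in (8) is at most $C\mathcal E_t(\eta)$. The same holds for $\alpha w$ with $1/R\le\alpha\le1$.

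*Step 2: comparison along an orbit.* Let $\max\{1,t/R\}\le t'\le t$. Take $w$ with $\bar w=\delta_t\xi$ and $L(w)\le\|\delta_t\xi\|+1$. By (3), the value of $(t'/t)w$ is within $C(t-t')/t^2$ of $\delta_{t'}\xi$ in the norm $|\cdot|_t$. Theorem 11 and Step 1 yield
$$\ell(\delta_{t'}\xi)\le\frac{t'}t\,\|\delta_t\xi\|+C\,\mathcal E_t\Big(\frac{1+t-t'}{t^2}\Big). \tag{10}$$
Taking $t'=t$ and recalling that $\|x\|\le\ell(x)+C$, we get
$$\big|\ell(\delta_t\xi)-\|\delta_t\xi\|\big|\le C\,\mathcal E_t(t^{-2}). \tag{11}$$

*Step 3: proof of (4).* Let $J_n(\xi)$ be the set of $t$ for which $n$ lies between $\ell(\delta_t\xi)$ and $\|\delta_t\xi\|$, inclusively. By Theorem A, for large $n$ all such $t$ are comparable with $n$.

Let $t'\le t$ belong to $J_n(\xi)$. Put $k=1+t-t'$ and $\mathcal E=n\big(k/(\kappa n^2)\big)^{1/(r-1)}$, so that $\mathcal E\ge1$. By (11), both $\ell(\delta_{t'}\xi)$ and $\|\delta_t\xi\|$ equal $n+O(\mathcal E)$. Then (10) gives $n\le(t'/t)n+C\mathcal E$, whence $k\le C\mathcal E$. This means $k^{r-2}\le Cn^{r-3}/\kappa$. Thus
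$$\operatorname{diam}J_n(\xi)\le C\,n^{1-\frac1{r-2}}\,\kappa(\xi)^{-\frac1{r-2}} .$$
By (9), the set $\{\delta_t\xi:t\in J_n(\xi)\}$ has measure $O(n^{d-1/(r-2)})$. This set contains $\{\ell=n\}$. It also contains the symmetric difference of $\{\ell\le n\}$ and $\{\|\cdot\|\le n\}$. This proves (4).

*Step 4: proof of (5).* Let $x=\delta_t\xi$. Take a word whose graded value is $x$ and whose length is at most $\|x\|_\infty+1$. By (3) we may apply Theorem 11 with $\eta=1/t$. It gives $\ell(x)\le\|x\|_\infty+C\mathcal E_t(1/t)$.

Next take a word whose value is $x$ and whose length is at most $\|x\|+1$. Theorem 11, applied in $G_\infty$, gives $\|x\|_\infty\le\ell(x)+C\mathcal E_t(1/t)$. Hence
$$\big|\ell(\delta_t\xi)-t\|\xi\|_\infty\big|\le C\,\mathcal E_t(\eta),\qquad \eta=1/t .$$
If $S$ is horizontal, then $\|\cdot\|=\|\cdot\|_\infty$, and by (11) the same inequality holds with $\eta=t^{-2}$.

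Suppose that exactly one of the numbers $\ell(\delta_t\xi)$ and $t\|\xi\|_\infty$ is at most $n$. Then $t\asymp n$, and $t$ lies within $C\mathcal E_t(\eta)$ of $n/\|\xi\|_\infty$. We integrate over $\Xi$ using (9). The measures of $\{\ell\le n\}$ and $\{\|\cdot\|_\infty\le n\}$ differ by $O(n^{d-1/(r-1)})$ in general, and by $O(n^{d-2/(r-1)})$ in the horizontal case. The second set has measure $cn^d$. ∎

*Proof of Theorem 7, parts 1 and 2.* For part 1, apply the first bound in (8) to a nearly shortest real word for $g\neq e$, with $n=\ell(g)$ and $\eta=n^{-2}$.

For $r=3$, inequality (11) reads $|\ell(x)-\|x\||\le C\kappa(\xi)^{-1/2}$ for $x=\delta_t\xi$, $t\ge1$. By (9), the integral of $|\ell-\|\cdot\||$ over $\{\ell\le n\}$ is $O(n^d)$. The Stoll norm varies by $O(1)$ on each set $gF$, and part 2 follows. Part 3 is proved in Example 14. ∎

## V. The endpoints of narrow words

This section proves Lemma 12. All brackets are those of $G_\infty$, and functionals on $V_r$ are extended by zero to the other layers.

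We use the following standard facts about semialgebraic sets [2], [19]:

- Semialgebraic selections exist, and they are smooth on the strata of a suitable finite partition.
- In a semialgebraic family of functions of one variable, each member is $C^1$ and monotone on a uniformly bounded number of intervals, which cover its domain up to boundedly many points.
- A semialgebraic function that tends to zero as $s\downarrow0$ is $O(s^{\gamma'})$ for some $\gamma'>0$.
- The $\varepsilon$-neighbourhood of a compact semialgebraic set of positive codimension has measure $O(\varepsilon)$.

It suffices to consider $s\le1/2$.

*Step 1: a semialgebraic set containing $W(R,s)$.* Let $w$ have length at most $R$ and width at most $s$. Let $X(t)$ be the polygonal path through the points $\pi_1p_i$. For some unit $\lambda$ we have $|\beta_\lambda X(t)|\le s$ for all $t$. Choose an orthonormal basis $(e_i)$ of $V_1$ whose images $\beta_\lambda e_i$ are orthogonal. The coordinates of the path then satisfy $|\beta_\lambda e_i|\,|X^i(t)|\le s$.

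For a sequence $I=(i_1,\dots,i_j)$, write $[e_I]=[e_{i_1},[e_{i_2},\dots,e_{i_j}]\dots]$. By the Chen–Strichartz formula [16],
$$\bar w^\infty=\sum_{|I|\le r}c_I[e_I],$$
where $c_I$ is a universal linear combination of iterated integrals of $dX^{i_1},\dots,dX^{i_j}$ in various orders. Performing the integration against $dX^i$ first shows that $|c_I|\le C\max_t|X^i(t)|$ for each $i\in I$.

Put $b_I=\max_{i\in I}|\beta_\lambda e_i|$. For a suitable constant $C_1$, the set $W(R,s)$ is contained in the set $T_s$ of all points
$$x=\sum_Ic_I[e_I]+y,\qquad |c_I|\le C_1,\quad b_I|c_I|\le C_1s,\quad |y|\le s. \tag{12}$$
Here $\lambda$ ranges over all unit functionals and $(e_i)$ over all orthonormal bases. The sets $T_s$, $s\ge0$, form a semialgebraic family of compact sets, which decrease to $T_0$ as $s\downarrow0$.

*Step 2: a differential inequality.* Let the data in (12) depend smoothly on a parameter, and denote derivatives by primes. For $|I|=r$ we have $|\lambda([e_I])|\le Cb_I$.

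The derivative of $[e_I]$ is a sum of brackets in which one factor $e_i$ is replaced by $e_i'$. By the Jacobi identity, each of them is a linear combination of right-normed brackets with $e_i'$ innermost. The outermost factor is then a basis vector indexed by an entry of $I$. Hence $|\lambda([e_I]')|\le Cb_I|e'|$, and
$$|\lambda(x')|\le C\sum_{|I|=r}b_I\big(|c_I'|+|c_I|\,|e'|\big)+|y'| . \tag{13}$$

*Step 3: $T_0$ has codimension at least two.* Suppose not. Then $T_0$ contains a smooth hypersurface $H$ on which the data in (12) can be chosen smoothly, with $y=0$. After shrinking $H$, we may assume that each $c_I$ vanishes either everywhere or nowhere on $H$.

Since $b_Ic_I=0$, the right side of (13) vanishes along every curve in $H$. So the tangent hyperplane at $x$ is $\ker\lambda(x)$, which contains $V_1$. It follows that $H$ is locally invariant under translations by $V_1$. These translations preserve the tangent hyperplanes, so $\lambda(x+X)=\pm\lambda(x)$ for small $X\in V_1$.

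On the other hand, the conditions $b_Ic_I=0$ for $|I|=1$ give $\beta_{\lambda(x)}\pi_1x=0$ at every point of $H$. Comparing $x$ with $x+X$, we find $\beta_{\lambda(x)}X=0$ for all small $X\in V_1$. This contradicts $\beta_{\lambda(x)}\ne0$.

*Step 4: sections by lines.* Let $\zeta$ run through an orthonormal basis of $V_r$. Let $T_s^\zeta$ be the part of $T_s$ obtained with $|\lambda(\zeta)|\ge(\dim V_r)^{-1/2}$. These parts cover $T_s$.

Choose the data in (12) semialgebraically in $(s,x)$ for $x\in T_s^\zeta$, and restrict them to a line parallel to $\zeta$. Apart from boundedly many points, the intersection of this line with $T^\zeta_s$ splits into at most $C$ intervals on which every coordinate of the data is $C^1$ and monotone. The bound is uniform in $s$ and in the line.

On these intervals $x'=\zeta$. Also $b_I\le Cs/(s+|c_I|)$, by (12) and because $b_I\le C$. Thus (13) becomes
$$1\le Cs\sum_I\frac{|c_I'|}{s+|c_I|}+Cs|e'|+C|y'| .$$
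Integrating and using monotonicity, we see that the intersection has length at most $Cs\log(1/s)$.

*Step 5: conclusion.* The largest distance from a point of $T_s$ to $T_0$ is a semialgebraic function of $s$ that tends to zero. It is therefore at most $Cs^{\gamma'}$ for some $\gamma'>0$. By Step 3, the projection of $T_0$ to the hyperplane $\zeta^\perp$ has positive codimension. Hence the projection of $T_s$ has measure at most $Cs^{\gamma'}$. Step 4 and Fubini's theorem give
$$\operatorname{vol}T_s\le Cs^{1+\gamma'}\log(1/s).$$
Lemma 12 follows with $\gamma=\gamma'/2$. ∎

## VI. Examples

**Example 13.** A free basis of the free nilpotent group of class three and rank $m\ge2$, taken together with its inverses, is horizontal. By Corollary 6,
$$\#B_n=cn^d+O(n^{d-1}),\qquad d=m^3+m^2-m .$$
The same formula, with $d=10$, holds for the group of unitriangular $4\times4$ integer matrices with the generators $I\pm E_{i,i+1}$.

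**Example 14.** We prove part 3 of Theorem 7 in the Engel group, which is also the setting of Bodart's counterexample. The count of backward steps below is an estimate of the kind used in [1]. The new point is to compare two elements that are conjugate in $G$.

Let $G=\mathbb R^4$ with the product
$$(\tau,x,p,q)(\tau',x',p',q')=(\tau+\tau',\ x+x',\ p+p'+x\tau',\ q+q'+2xp'+x^2\tau').$$
A path from the origin in the $(\tau,x)$-plane represents the element formed by its endpoint and the integrals $p=\int x\,d\tau$ and $q=\int x^2d\tau$. The diagonal steps
$$a=(1,1,\tfrac12,\tfrac13),\qquad b=(1,-1,-\tfrac12,\tfrac13)$$
generate a lattice $\Gamma$. Let $S=\{a^{\pm1},b^{\pm1}\}$ and $f=(0,-\frac12,0,0)$. Consider
$$g_m=(ab)^m=(2m,0,m,\tfrac{2m}3),\qquad g_m'=fg_mf^{-1}=(2m,0,0,\tfrac m6).$$
Every letter changes $\tau$ by $\pm1$, so $\ell(g_m)=2m$. For even $m$ we have $g_m'=(abba)^{m/2}(0,0,0,-\frac m2)$. Since $\Gamma$ contains a nonzero rational central element, $g_m'\in\Gamma$ for all multiples $m$ of some fixed integer.

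Take a word for $g'_m$ with $j$ backward steps, that is, $j$ letters from $\{a^{-1},b^{-1}\}$. Its length is $2m+2j$. Say that a step has *level* $k\ge0$ if it joins heights of absolute values $k$ and $k+1$. Such a step contributes $k^2+k+\frac13$ to $q$ when it goes forward, and the opposite amount when it goes backward. Therefore
$$\sum_{\rm backward}(k^2+k)-\sum_{\rm forward}(k^2+k)=\frac m2 . \tag{14}$$

Let $K\ge1$ be the highest level of a backward step. The first sum in (14) is at most $2jK^2$. The path has steps of all levels $0,\dots,K$, and at least $K+1-j$ of these levels occur in forward steps. If $K\ge48j$, the second sum is at least
$$\frac{(K-j)^3}3\ge \frac{K^3}{24}\ge2jK^2,$$
which contradicts (14). Thus $K<48j$, and (14) gives $m\le Cj^3$. We conclude that
$$\ell(g_m')-\ell(g_m)\ge m^{1/3}/C,$$
while $\ell(g_m')\le Cm$ by Theorem A.

Every left-invariant metric $\varrho$ on $G$ satisfies $|\varrho(e,g_m')-\varrho(e,g_m)|\le2\varrho(e,f)$. Hence, at one of the two points $g_m$ and $g_m'$, it differs from $\ell$ by at least $m^{1/3}/C-\varrho(e,f)$. This proves part 3 of Theorem 7. ∎
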